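# Nodal circles of spherical harmonics and the irreducibility of associated Legendre functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a circle on the round sphere $S^2$ lies in the nodal sets of eigenfunctions with infinitely many distinct eigenvalues only if it is a great circle. This answers a question of Bourgain and Rudnick. It follows that the harmonic functions vanishing on a right circular cone in $\mathbb R^3$ form a finite-dimensional space. We deduce both statements from a uniform version of Stieltjes' irreducibility conjecture: apart from the factor $x$, the $k$th derivative of the Legendre polynomial $P_n$ is irreducible over $\mathbb Q$ for all large $n$ and all $0\le k\le n-(\log n)^4$.

## 1. Introduction

Bourgain and Rudnick [BR] proved that a curve of nonzero curvature on the standard flat two-torus lies in the nodal sets of eigenfunctions for only finitely many eigenvalues. In [BR, §1.4] they asked whether a parallel of $S^2$ other than the equator can lie in the nodal sets of infinitely many eigenfunctions. The question is also raised in [TZ].

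The eigenspace of degree $n$ is spanned by the functions
$$e^{\pm ik\varphi}\sin^k\theta\;P_n^{(k)}(\cos\theta),\qquad 0\le k\le n,$$
where $P_n^{(k)}$ is the $k$th derivative of $P_n$. The question is therefore whether
$$\mathcal N(\alpha)=\{(n,k):0\le k\le n,\ P_n^{(k)}(\alpha)=0\}$$
is finite for every $\alpha\ne0$.

### Previous results

Stieltjes' conjectures of 1890 concern the zonal case $k=0$. Kadets and Mangoubi [KM] proved finiteness in that case. Deng proved that distinct Legendre polynomials have no common nonzero root [D1], and that they are irreducible apart from the factor $x$ [D2].

Nguyen-Dang [N] determined their Galois groups. He also proved the corresponding irreducibility of $P_n^{(k)}$ for $k=1$, and whenever $\lfloor (n-k)/2\rfloor\ge\max(8k,M_0)$ with $M_0$ an absolute constant. This is roughly the range $k\le n/17$.

To my knowledge, $\mathcal N(\alpha)$ was not known to be finite for any $\alpha$ for which it is nonempty. The most studied value is $\alpha=1/\sqrt3$, which corresponds to the cone $x_1^2+x_2^2=2x_3^2$. Mangoubi and Weller Weiser [MW] asked whether the harmonic functions vanishing on this cone form a finite-dimensional space. They proved that $k$ must be even and that each $k$ admits at most one $n$. Nguyen-Dang [N] added that $23k>4(n-1)$ for large $n$. For *generic* harmonic quadratic cones, finite dimensionality was proved by Greilhuber [G].

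### New results

**Theorem 1.**

(a) For $0<|\alpha|<1$, the set $\mathcal N(\alpha)$ is finite. More precisely, $\#\mathcal N(\alpha)\le C(\log(2/|\alpha|))^8$ with an absolute constant $C$.

(b) For each $\delta>0$, all but finitely many $\alpha$ with $\delta\le|\alpha|<1$ satisfy $\#\mathcal N(\alpha)\le1$.

**Corollary 2.**

(a) A circle on $S^2$ lies in the nodal sets of eigenfunctions with infinitely many distinct eigenvalues if and only if it is a great circle.

(b) Let $0<|\alpha|<1$. The harmonic functions on the unit ball of $\mathbb R^3$ that vanish on the cone $x_3=\alpha|x|$ form a finite-dimensional space of polynomials.

Put $F_{n,k}=P_n^{(k)}$ if $n-k$ is even, and $F_{n,k}=P_n^{(k)}/x$ if $n-k$ is odd.

**Theorem 3.** There is an absolute constant $n_0$ such that $F_{n,k}$ is irreducible over $\mathbb Q$ whenever $n\ge n_0$ and $0\le k\le n-(\log n)^4$.

**Corollary 4.** For all but at most $T^{3/4+o(1)}$ integers $n\le T$, every one of the polynomials $F_{n,k}$, $0\le k\le n-2$, is irreducible.

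Some exceptions are unavoidable. The polynomial $F_{n,n-2}$ is proportional to $(2n-1)x^2-1$, so it is reducible when $2n-1$ is a square. It is also proportional to $F_{3n-1,3n-4}$, so Theorem 1(b) fails for $\delta=0$. We do not compute $n_0$, and we do not treat curves other than circles.

### Method

Write $N=n-k$. Theorem 3 follows from two incompatible bounds.

First, every nonzero root has degree $\gg N/\log n$ over $\mathbb Q$ (§§3–4). We compare the real and $p$-adic sizes of the derivative at a root, using the Legendre function of the second kind. This idea comes from [D2] and was developed in [N]. We reach all orders $k$ by introducing a weight that depends on $k/n$, and by sorting the primes according to two fractional parts.

Second, in the range of Theorem 3, a reducible $F_{n,k}$ has a factor of degree $\ll(N\log n)^{1/2}$ (§§5–6). Here we place opposite charges on the roots of two factors and use the positivity of logarithmic energy at every place of $\mathbb Q$. This positivity is a standard tool in adelic equidistribution; see [FR].

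The proofs do not use the theorems of [D1], [D2] or [N].

## 2. Notation and classical formulas

Throughout, $0\le k\le n-2$ and
$$N=n-k=2m+\varepsilon,\qquad \varepsilon\in\{0,1\},\qquad \ell=m+k.$$
Thus $n=m+\ell+\varepsilon$ and $n+k=2\ell+\varepsilon$. Implied constants are absolute, and $\{t\}$ is the fractional part of $t$. For each prime $p$ we fix an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$, with $|p|_p=1/p$.

A *root* means one of the $2m$ roots of $F_{n,k}$. The roots are simple and nonzero, and they lie in $(-1,1)$. The facts below are classical; see [DLMF, Chapters 14 and 18].

The polynomial $P_n^{(k)}$ satisfies
$$(1-x^2)y''-2(k+1)xy'+N(n+k+1)y=0.\tag{1}$$
Solving by power series at $0$ gives the two solutions
$$y=\sum_{j=0}^m(-1)^j\binom mj\prod_{i=0}^{j-1}\frac{2i+2\varepsilon+1+2\ell}{2i+2\varepsilon+1}\;x^{2j+\varepsilon},\tag{2}$$
$$z=\sum_{j\ge0}\binom{\ell+j}{j}\prod_{i=0}^{j-1}\frac{2i+1-2\varepsilon-2m}{2i+3-2\varepsilon}\;x^{2j+1-\varepsilon}.\tag{3}$$
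Their Wronskian is $yz'-y'z=(-1)^\varepsilon(1-x^2)^{-k-1}$. From now on, $y$ denotes the polynomial (2). Rodrigues' formula gives
$$P_n^{(k)}=\kappa_1y,\qquad \kappa_1=(-1)^m\frac{(n+k)!}{2^{m+\ell}\,m!\,\ell!}.$$

The monic multiple of $F_{n,k}$ is
$$\sum_{i=0}^m(-1)^i\frac{\binom N{2i}(2i-1)!!}{(2n-1)(2n-3)\cdots(2n+1-2i)}\,x^{2m-2i}.\tag{4}$$
At $x=1$ we have $P_n(1+2X)\in\mathbb Z[X]$ and
$$\frac{y(1+2X)}{y(1)}=\sum_{i=0}^N\binom Ni\frac{(n+k+1)\cdots(n+k+i)}{(k+1)\cdots(k+i)}X^i.\tag{5}$$

The Legendre function of the second kind is $Q_n=P_nL-W$, where
$$L=\frac12\log\frac{1+x}{1-x},\qquad W=\sum_{j=1}^n\frac{P_{j-1}P_{n-j}}j.$$
Hence $Q_n^{(k)}=P_n^{(k)}L+R$, where $(1-x^2)^kR\in\mathbb Q[x]$ has degree at most $n+k-1$. The function $Q_n^{(k)}$ solves (1), has parity opposite to that of $y$, and satisfies
$$P_n^{(k)}Q_n^{(k+1)}-P_n^{(k+1)}Q_n^{(k)}=\frac{(n+k)!}{N!}(1-x^2)^{-k-1}.\tag{6}$$

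With $L_\infty=\frac12\log\frac{x+1}{x-1}$, we have $P_nL_\infty-W=O(x^{-n-1})$ as a Laurent series at infinity. Differentiating $k$ times gives
$$P_n^{(k)}L_\infty+R=O(x^{-n-k-1}).\tag{7}$$

For a root $\alpha$, put
$$D(\alpha)=(1-\alpha^2)\,y'(\alpha)\ne0.$$

## 3. The derivative at a root

**Lemma 5 (the real place).** Every root $\alpha$ satisfies
$$n(n+1)(1-\alpha^2)\ge k^2+1,\qquad |D(\alpha)|\ge\frac{(1-\alpha^2)^{-k/2}}{n+1}.$$
Distinct roots differ by at least $(n+1)^{-3}$.

*Proof.* Put $x=\tanh\tau$ and $f(\tau)=(1-x^2)^{k/2}y(x)$. Then (1) becomes
$$f''+\Phi f=0,\qquad \Phi(\tau)=n(n+1)\operatorname{sech}^2\tau-k^2,$$
and $f'(\tau)\to0$ as $\tau\to\infty$. By symmetry we may assume that $\alpha=\tanh\tau_0$ with $\tau_0>0$.

Let $h(s)=f(\tau_0+s)/f'(\tau_0)$. Let $s_1$ be the first positive zero of $h'$, or $\infty$ if there is none. Then $h>0$ on $(0,s_1)$, and
$$1=\int_0^{s_1}\Phi(\tau_0+s)h(s)\,ds.$$
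Since $\Phi$ decreases on $[0,\infty)$, this forces $\Phi(\tau_0)>0$. The integrand is positive only on an initial interval. On that interval $h$ is concave, so $h(s)\le s$.

The inequality $\cosh(\tau_0+s)\ge\cosh\tau_0\cosh s$ gives $\Phi(\tau_0+s)\le\Phi(\tau_0)\operatorname{sech}^2s$. Therefore
$$1\le\Phi(\tau_0)\int_0^\infty s\operatorname{sech}^2s\,ds=\Phi(\tau_0)\log2.$$
Thus $\Phi(\tau_0)\ge1$, which is the first inequality.

On $[0,\tau_0]$, the Sonin function $f^2+f'^2/\Phi$ has derivative $-\Phi'f'^2/\Phi^2\ge0$. Its value at $0$ is either $1$ or $1/\Phi(0)$, so it is at least $(n+1)^{-2}$. Hence $|f'(\tau_0)|\ge(n+1)^{-1}$. Since $f'(\tau_0)=(1-\alpha^2)^{k/2}D(\alpha)$, the second inequality follows.

By Sturm comparison, the zeros of $f$ are at least $\pi/(n+1)$ apart. Between two roots, $dx/d\tau=1-x^2\ge(n+1)^{-2}$ by the first inequality. This proves the last assertion. ∎

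**Lemma 6 (all primes).** For every prime $p$ and every root $\alpha$,
$$|D(\alpha)|_p\ge\frac{1}{96n^3}\max\bigl(|4|_p,\,|1-\alpha^2|_p\bigr)^m.$$

*Proof.* Put $x=1+2X$ and $\partial_i=\frac1{i!}(d/dX)^i$. These operators preserve $\mathbb Z[X]$. Define
$$U=\partial_kP_n=\frac{2^k}{k!}P_n^{(k)}\in\mathbb Z[X],\qquad V=\frac{2^k}{k!}R=\sum_{i=1}^k(\partial_{k-i}P_n)(\partial_iL)-\partial_kW.$$
We have $\partial_iL=\pm\frac1{2i}\bigl((X+1)^{-i}-X^{-i}\bigr)$. So $V_1=(X(X+1))^kV$ is a polynomial whose coefficients have $p$-adic absolute value at most $2n$.

At $X_0=(\alpha-1)/2$, equation (6) reads
$$X_0(X_0+1)\,U'(X_0)\,V_1(X_0)=\pm\frac12\binom{n+k}k\binom nk.\tag{8}$$
A prime power dividing $\binom ab$ is at most $a$. Hence the right side has $p$-adic absolute value at least $(2n)^{-2}$.

We claim that
$$|V_1(X_0)|_p\le6n\max(1,|X_0|_p)^{-N-1}.\tag{9}$$
This is clear if $|X_0|_p\le1$. Otherwise $|X_0|_p\ge2^{1/N}$, because $X_0$ has degree at most $N$. Since $L_\infty=\frac12\log(1+1/X)$, equation (7) gives
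$$UL_\infty+V=\sum_{i\ge n+k+1}c_iX^{-i},\qquad |c_i|_p\le2(N+i).$$
These series converge $p$-adically at $X_0$, and $U(X_0)=0$. The numbers $(N+i)|X_0|_p^{-i}$ decrease for $i\ge n+k+1$, since $1+\frac1{2n+1}\le2^{1/N}$. Therefore
$$|V(X_0)|_p\le2(2n+1)|X_0|_p^{-n-k-1}.$$
Multiplying by $|X_0|_p^{2k}$ proves (9).

Write $U=\kappa y$. Then $\kappa$ is the coefficient of $x^\varepsilon$ in $U$, so $2^N\kappa\in\mathbb Z$. Also $D(\alpha)=-2X_0(X_0+1)U'(X_0)/\kappa$. By (8) and (9),
$$|D(\alpha)|_p\ge(24n^3)^{-1}\max(|2|_p,|\alpha-1|_p)^{N+1}.$$
To finish, note that $\max(|2|_p,|\alpha-1|_p)^2=\max(|4|_p,|1-\alpha^2|_p)\ge1/4$, and that $m\le(N+1)/2\le m+1$. ∎

**Lemma 7 (units).** Let $p$ be an odd prime, and let $\alpha$ be a root with $|\alpha|_p=|1-\alpha^2|_p=1$.

(a) We always have $|D(\alpha)|_p\ge1/(2n)$.

(b) If $p^2>2n$ and $\{m/p\}>1/2$, then $|D(\alpha)|_p\ge1$.

(c) If $p>m$, then $|D(\alpha)|_p\ge1$.

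(d) If $m<p<2m$ and $\{\ell/p\}>1/2$, then $|D(\alpha)|_p\ge p$.

*Proof.* Write $\|\cdot\|$ for the largest $p$-adic absolute value of a coefficient of a polynomial in $x$.

By parity, $Q_n^{(k)}=\kappa_2z$ for a constant $\kappa_2$, and (6) gives $\kappa_1\kappa_2=\pm(n+k)!/N!$. Put
$$c=\frac{\kappa_1}{\kappa_2}=\pm\frac{N!\,(n+k)!}{4^{m+\ell}\,m!^2\,\ell!^2},\qquad S=(1-x^2)^k(z-cyL).$$
Then $S=(1-x^2)^kR/\kappa_2$ is a rational polynomial of degree less than $2n$. Evaluating the Wronskian of $y$ and $z$ at $\alpha$ gives
$$D(\alpha)S(\alpha)=\pm1.$$
Thus $|D(\alpha)|_p\ge\|S\|^{-1}$. To bound $\|S\|$, it suffices to bound the Taylor coefficients of $z$ and $cyL$ in degrees less than $2n$. Only these degrees are considered in the proofs of (a) and (b).

By (2), the coefficient of $x^{2j+\varepsilon}$ in $cy$ is
$$\pm4^{-m}(2m+1)^\varepsilon\binom{2m}m\binom mj\binom{\ell+j+\varepsilon-1/2}{\ell}\in\mathbb Z_p.\tag{10}$$

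(a) The coefficients of $L=\sum_{i\ge0} x^{2i+1}/(2i+1)$ have absolute value at most $2n$. By (10), so do those of $cyL$.

In the product in (3), the numerators and the denominators each run through $j$ consecutive odd integers, and the denominators lie in $[1,2n)$. For each power of $p$, the numbers of its multiples in the two lists differ by at most one. So the coefficients of $z$ also have absolute value at most $2n$. Hence $\|S\|\le2n$.

(b) Now the coefficients of $L$ have absolute value at most $p$, and $p$ divides $\binom{2m}m$. By (10), the coefficients of $cyL$ are $p$-integral.

Each factor of the product in (3) has the form $(t-2m-2)/t$, where $t$ runs through consecutive odd integers starting at $1$ or $3$. Let $m_0\in[(p+1)/2,\,p-1]$ be the residue of $m$ modulo $p$. The denominator is first divisible by $p$ at $t=p$. The numerator is divisible by $p$ at $t=2m_0+2-p$, which lies in $[3,p]$.

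Both divisibilities recur with period $2p$, and no denominator is divisible by $p^2$. So the coefficients of $z$ are $p$-integral, and $\|S\|\le1$.

(c) Scale $y$ to have norm $1$, and let $\bar y\in\mathbb F_p[x]$ be its reduction. Let $\mu$ be the multiplicity of $\bar\alpha$ as a zero of $\bar y$. The point $-\bar\alpha\ne\bar\alpha$ has the same multiplicity, so $\mu\le m<p$.

If $\mu\ge2$, the lowest-order term of (1) at $\bar\alpha$ gives $(1-\bar\alpha^2)\mu(\mu-1)=0$, which is impossible. Hence $\mu=1$, and
$$|D(\alpha)|_p=\|y\|\ge1.$$

(d) Take $j=(p+1)/2-\varepsilon\le m$ in (2). The binomial coefficient is a unit. The denominators are the odd integers $t$ with $2\varepsilon+1\le t\le p$, and the numerators are $t+2\ell$.

Since $\{\ell/p\}>1/2$, the residue of $-2\ell$ in $[1,p]$ is even. So no numerator is divisible by $p$, and $\|y\|\ge p$. The equality in (c) finishes the proof. ∎

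## 4. There are no roots of small degree

**Proposition 8.** Every root has degree $\gg m/\log n$ over $\mathbb Q$, uniformly in $k$.

*Proof.* Suppose not. Then there is a sequence of pairs $(n,k)$, with roots $\alpha$ of degree $d$, along which $d\log n=o(m)$. In particular $m\to\infty$, and we may assume $n\ge96$.

Put $s=\lceil10d\log n\rceil=o(m)$. We will choose integers $a,b\ge s$ with $a+b=m-s$, and apply the product formula to
$$\xi=\frac{D(\alpha)}{\alpha^{2a}(1-\alpha^2)^b}.$$
Each bound below holds for every conjugate of $\alpha$.

*Odd primes.* Suppose that $\alpha$ and $1-\alpha^2$ are not both $p$-adic units. Then one of $|\alpha|_p$, $|1-\alpha^2|_p$, $|\alpha|_p^{-1}$ is less than $1$. It is at most $p^{-1/d}$, since $\mathbb Q_p(\alpha)$ has ramification index at most $d$. In these three cases Lemma 6 gives, respectively,
$$n^4|\xi|_p\ge|\alpha|_p^{-2a},\qquad n^4|\xi|_p\ge|1-\alpha^2|_p^{-b},\qquad n^4|\xi|_p\ge|\alpha|_p^{2s}.$$
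In each case, $|\xi|_p\ge n^{-4}p^{s/d}\ge p$.

If both numbers are units, then $|\xi|_p=|D(\alpha)|_p$, and Lemma 7 applies. Define two sets of odd primes:
$$\mathcal G=\bigl\{p:\ m<p<2m,\ \{\ell/p\}>\tfrac12\bigr\},$$
$$\mathcal B=\bigl\{p\le m:\ p^2\le2n\ \text{ or }\ \{m/p\}<\tfrac12\bigr\}.$$
In all cases, $|\xi|_p\ge p$ for $p\in\mathcal G$, $|\xi|_p\ge1/(2n)$ for $p\in\mathcal B$, and $|\xi|_p\ge1$ for every other odd prime.

*The prime 2.* If $|\alpha|_2\le1$, Lemma 6 gives
$$|\xi|_2\ge n^{-4}\max(\tfrac14,|1-\alpha^2|_2)^{m-b}\ge n^{-4}4^{-a-s}.$$
If $|\alpha|_2>1$, it gives the stronger bound $|\xi|_2\ge n^{-4}$.

*The real place.* Put $b'=b+k/2$. By Lemma 5,
$$(n+1)|\xi|\ge\min_{0<t<1}t^{-a}(1-t)^{-b'}=\frac{(a+b')^{a+b'}}{a^a\,b'^{\,b'}}.$$

Apply the product formula to the norm of $\xi$, take logarithms, and divide by $d$. This gives
$$a\,g(b'/a)+\sum_{p\in\mathcal G}\log p\le\#\mathcal B\,\log(2n)+o(m),\tag{11}$$
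where
$$g(\beta)=(1+\beta)\log(1+\beta)-\beta\log\beta-\log4.$$
The function $g$ is increasing. It satisfies $g(\beta)\ge\log\frac{1+\beta}4$ and $g(4)=5\log\frac54>1.11$.

Put $\lambda=\ell/m\ge1$. After passing to a subsequence, one of the following cases holds throughout.

**Case 1: $\lambda\ge9$.** Take $b=s$ and $a=m-2s$. Then $b'/a\ge(\lambda-1)/2\ge4$. So $g_0=g(b'/a)$ satisfies $g_0>1.11$ and $g_0\ge\log\frac{\lambda+1}8$. It follows that $\log(2n)\le\log m+g_0+O(1)$.

Since $\#\mathcal B\le\pi(m)\sim m/\log m$, inequality (11) gives $(1-o(1))g_0\le1+o(1)$. This contradicts $g_0>1.11$.

**Case 2: $1\le\lambda\le9$.** Take $a=\lfloor(m+\ell)/10\rfloor-2s$ and $b=m-s-a$. Both are at least $s$ for large $m$. Since $a+b'=(m+\ell)/2-s$, we have $b'/a\to4$. Thus
$$a\,g(b'/a)\ge0.111(\lambda+1)m-o(m).$$

A prime $p\le m$ has $\{m/p\}<1/2$ exactly when $m/(i+\frac12)<p\le m/i$ for some integer $i\ge1$. Here $n\ll m$, so the prime number theorem gives
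$$\frac{\#\mathcal B\,\log(2n)}m\longrightarrow\sum_{i\ge1}\Bigl(\frac1i-\frac1{i+1/2}\Bigr)=2-2\log2<0.614.$$
It also gives $\sum_{p\in\mathcal G}\log p=(|E_\lambda|+o(1))m$, uniformly in $\lambda$. Here $|E_\lambda|$ is the measure of
$$E_\lambda=\{t\in(1,2):\{\lambda/t\}>1/2\}.$$

Inequality (11) therefore implies
$$0.111(\lambda+1)+|E_\lambda|\le0.614+o(1).\tag{12}$$
The following table contradicts (12) for every $\lambda\in[1,9]$.

| Range of $\lambda$ | Subset of $E_\lambda$ | Its measure is at least | Left side of (12) is at least |
|---|---|---|---|
| $[1,2]$ | $(1,2\lambda/3)\cup(\lambda,2)$ | $1-\lambda/3$ | $0.666$ |
| $[2,3]$ | $(\lambda/2,\,2\lambda/3)$ | $1/3$ | $0.666$ |
| $[3,5]$ | $(\lambda/3,\,2\lambda/5)$ | $1/5$ | $0.644$ |
| $[5,9]$ | $\varnothing$ | $0$ | $0.666$ |

In the first row, the interval $(1,2\lambda/3)$ is empty if $\lambda\le3/2$. ∎

## 5. Clusters of conjugate roots

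**Lemma 9.** Let $p>N$ be prime, and let $1\le j\le m$.

(i) Suppose that $v_p(2n+1-2j)=1$. Then exactly $2j$ roots satisfy $|\alpha|_p>1$. They have $|\alpha|_p=p^{1/(2j)}$ and are conjugate over $\mathbb Q_p$.

(ii) Suppose that $e=v_p(k+j)\ge1$ and $\gcd(e,j)=1$. Then exactly $j$ roots satisfy $|\alpha-1|_p<1$. They have $|\alpha-1|_p=p^{-e/j}$ and are conjugate over $\mathbb Q_p$.

*Proof.* (i) The $i$th coefficient in (4) has valuation $0$ for $i<j$, and valuation $-1$ for $i\ge j$. The Newton polygon gives the number and the absolute value of the large roots. Their valuation has denominator $2j$, so they form a single orbit over $\mathbb Q_p$.

(ii) Among $k+1,\dots,k+N$, only $k+j$ is divisible by $p$. For $1\le i\le j$ we have $n+k+i\equiv N-2j+i\pmod p$ and $0<N-2j+i<p$.

So the $i$th coefficient in (5) has valuation $0$ for $i<j$, exactly $-e$ for $i=j$, and at least $-e$ for $i>j$. The only edge of negative slope in the Newton polygon joins $(0,0)$ to $(j,-e)$. Its slope has denominator $j$, and the conclusion follows as in (i). ∎

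Call an integer $j\in(m/100,m]$ *good* if the hypothesis of (i) or (ii) holds for some prime $p>N$.

**Lemma 10.** If $n$ is large and $N\ge(\log n)^4$, there are $\gg m/\log m$ good integers, all of the same type. Their associated primes are distinct.

*Proof.* A prime $p>N$ cannot serve two values of $j$ of the same type, so only the count needs proof. Write $n=N^u$.

Suppose first that $u\le3/2$. Ingham's theorem [I] states that, for fixed $\eta>5/8$,
$$\pi(t+h)-\pi(t)\sim h/\log t\qquad(t^\eta\le h\le t).$$
Since $m\gg n^{2/3}$, the interval $(2n-2m,\,2n-m]$ contains $\gg m/\log m$ primes. Each exceeds $N$ and equals $2n+1-2j$ with $m/2<j\le m$. These $j$ are good of type (i).

Now suppose that $u>3/2$, so that $k\ge n/2$. Put $u'=u-\frac12$. The hypothesis on $N$ gives $1<u'<m^{1/4}$. Let $J$ be the set of integers in $(m/100,m]$, and let $H=\#J$. Define:

- $\nu_0$, the number of $j\in J$ with no prime factor $\le u'$;
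- $\nu_1$, the number of $j\in J$ such that $k+j$ has no prime factor $>N$;
- $\nu_2$, the number of $j\in J$ such that $v_p(k+j)>u'$ for some prime $p>N$.

An integer counted by $\nu_0$ but not by $\nu_1$ or $\nu_2$ is good of type (ii). It suffices to show that $\nu_0-\nu_1-\nu_2\gg m/\log m$.

*Bound for $\nu_1$.* We use a deletion argument of Erdős. For each prime $p\le N$, delete from $J$ an index $j_p$ maximizing $v_p(k+j)$. For $j\ne j_p$ we have $v_p(k+j)\le v_p(j-j_p)$. Hence the product of the numbers $k+j$, over the undeleted indices counted by $\nu_1$, divides $(H-1)!$.

Thus $k^{\nu_1-\pi(N)}\le m^H$. Since $m\le N/2$ and $k\ge n/2$, we have $\log m/\log k\le1/u$. Therefore
$$\nu_1\le\pi(N)+H/u.$$

*Bound for $\nu_2$.* Suppose that $k+j=tp^e$ with $p>N$ and $e>u'$. Then $u-\frac12<e<u$, so $e\ge2$ is determined by $u$, and $t<\sqrt N$. For fixed $t$, two distinct numbers $tp^e$ of this kind differ by more than $N$. Hence $\nu_2\le\sqrt N$.

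*Bound for $\nu_0$ when $u'\le\log m\,\sqrt{\log\log m}$.* Let $\Pi=\prod_{p\le u'}(1-1/p)$. Inclusion–exclusion gives
$$\nu_0=H\Pi+O(2^{\pi(u')})=H\Pi+O(m^{o(1)}).$$
We have $\Pi\ge\prod_{2\le i\le u'}(1-1/i)\ge1/u'$. Mertens' theorem gives $\Pi\gg1/\log(2u)$. Use the first bound for bounded $u$ and the second for large $u$. Together they give $\Pi-1/u\gg1/\log(2u)$. Hence $\nu_0-\nu_1-\nu_2\gg m/\log\log m$.

*Bound for $\nu_0$ when $u'>\log m\,\sqrt{\log\log m}$.* Now $\nu_1+\nu_2\le(2+o(1))m/\log m$. The count $\nu_0$ includes the primes in $J$, and the elements of $J$ that are products of two primes exceeding $m^{1/4}$. By the prime number theorem and partial summation,
$$\nu_0\ge(0.99-o(1))\Bigl(1+\int_{1/4}^{1/2}\frac{dt}{t(1-t)}\Bigr)\frac m{\log m}.$$
The integral equals $\log3$, and $0.99(1+\log3)>2.07$. This completes the proof. ∎

## 6. Energy and the proof of Theorem 3

For a root $\alpha$, define
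$$r_\infty(\alpha)=\tfrac12(n+1)^{-3},\qquad r_p(\alpha)=\omega_p\,\frac{|1-\alpha^2|_p}{\max(1,|\alpha|_p)}.$$
Here $\omega_p=p^{-1/(p-1)}$ for $p\le N$, and $\omega_p=1$ for $p>N$.

**Lemma 11.** Distinct roots $\alpha,\beta$ satisfy $|\alpha-\beta|_p\ge r_p(\alpha)$ for every prime $p$. Moreover, every Galois-stable set $Z$ of roots satisfies
$$-\sum_v\sum_{\alpha\in Z}\log r_v(\alpha)\le Cm\log n,\tag{13}$$
where $v$ runs over all places of $\mathbb Q$ and $C$ is absolute.

*Proof.* Let $\gamma$ be one of $\alpha\pm1$ with the smaller $p$-adic absolute value. Then $\omega_p|\gamma|_p\ge r_p(\alpha)$.

Put $x=\alpha+\gamma t$ and $h(t)=y(x)/(\gamma y'(\alpha))$. By (1),
$$h''=-(k+1)\Bigl(\frac\gamma{x-1}+\frac\gamma{x+1}\Bigr)h'+N(n+k+1)\frac\gamma{x-1}\cdot\frac\gamma{x+1}\,h.$$
The functions $\gamma/(x\pm1)$ are power series in $t$ with $p$-integral coefficients. Also $h(0)=0$ and $h'(0)=1$. Repeated differentiation shows that every $h^{(i)}(0)$ is $p$-integral.

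For $1\le i\le N$ we have $|i!|_p\ge\omega_p^{i-1}$. So the linear term of $h$ strictly dominates when $0<|t|_p<\omega_p$, and $h$ has no zero there. This proves the first assertion.

For (13), we bound the four contributions separately.

- The real place contributes $O(m\log n)$.
- The factors $\omega_p$ contribute $\#Z\sum_{p\le N}\frac{\log p}{p-1}=O(m\log n)$.
- By the product formula, the factors $|1-\alpha^2|_p$ contribute $\sum_{\alpha\in Z}\log(1-\alpha^2)\le0$.
- By Gauss's lemma, $\sum_p\sum_{\alpha\in Z}\log\max(1,|\alpha|_p)$ is the logarithm of the leading coefficient of the primitive integer polynomial with root set $Z$. By (4), that coefficient divides $(2n-1)(2n-3)\cdots(2n+1-2m)$. The contribution is at most $m\log(2n)$. ∎

**Proposition 12.** Let $n$ be large and $N\ge(\log n)^4$. If $F_{n,k}$ has a rational factor of degree $d$ with $1\le d\le m$, then $d^2\ll m\log n$.

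*Proof.* Let $Z_1$ be the set of roots of the factor, and let $Z_2$ be the set of remaining roots. Put
$$w_\alpha=\frac1d\quad(\alpha\in Z_1),\qquad w_\alpha=-\frac1{2m-d}\quad(\alpha\in Z_2).$$
Then $\sum w_\alpha=0$ and $1/(2m)\le|w_\alpha|\le1/d$. For each place $v$, define
$$I_v=-\sum_{\alpha\ne\beta}w_\alpha w_\beta\log|\alpha-\beta|_v-\sum_\alpha w_\alpha^2\log r_v(\alpha).$$

For $i,j\in\{1,2\}$, the product of $\alpha-\beta$ over the pairs $(\alpha,\beta)\in Z_i\times Z_j$ with $\alpha\ne\beta$ is a nonzero rational number. By the product formula, the first terms of the $I_v$ sum to zero. Applying (13) to $Z_1$ and $Z_2$ gives
$$\sum_vI_v\le\frac{2Cm\log n}{d^2}.\tag{14}$$

*Every $I_v$ is nonnegative.* For $v=\infty$, spread the mass $w_\alpha$ uniformly over the circle in $\mathbb C$ with centre $\alpha$ and radius $r_\infty(\alpha)$. By Lemma 5, these circles have disjoint interiors. So $I_\infty$ is the logarithmic energy of the resulting signed measure. A compactly supported signed measure of total mass zero, whose positive and negative parts have finite energy, has nonnegative energy [ST, Lemma I.1.8].

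For a prime $p$, we have
$$I_p=\int_0^\infty\sum_\Delta\Biggl(\sum_{\substack{\alpha\in\Delta\\ r_p(\alpha)\le r}}w_\alpha\Biggr)^{2}\frac{dr}r\ \ge0,\tag{15}$$
where $\Delta$ runs over the distinct closed discs of radius $r$ in $\overline{\mathbb Q}_p$.

To verify (15), expand the square. A pair $(\alpha,\beta)$ occurs exactly when
$$r\ge\max\bigl(|\alpha-\beta|_p,\,r_p(\alpha),\,r_p(\beta)\bigr).$$
By Lemma 11, this maximum is $|\alpha-\beta|_p$ if $\alpha\ne\beta$. It is $r_p(\alpha)$ if $\alpha=\beta$. Now integrate up to a large radius. The terms from the upper limit cancel because $\sum w_\alpha=0$.

*Good integers contribute energy.* Let $j$ be good, with associated prime $p$. The cluster of roots in Lemma 9 is a single orbit over $\mathbb Q_p$. It therefore lies entirely in $Z_1$ or entirely in $Z_2$.

In type (i), take $1\le r<p^{1/(2j)}$. The disc $|x|_p\le r$ contains exactly the roots outside the cluster, and these have $r_p(\alpha)\le1$. Their total weight is minus the weight of the cluster, so its absolute value is at least $j/m$. By (15),
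$$I_p\ge\Bigl(\frac jm\Bigr)^2\frac{\log p}{2j}.$$

In type (ii), take $p^{-e/j}\le r<1$. The disc $|x-1|_p\le r$ contains exactly the roots in the cluster, and these have $r_p(\alpha)=p^{-e/j}$. By (15),
$$I_p\ge\Bigl(\frac j{2m}\Bigr)^2\frac{e\log p}j.$$

In both cases $I_p\gg(\log m)/m$, since $j>m/100$ and $p>m$. Lemma 10 supplies $\gg m/\log m$ distinct such primes. Hence $\sum_vI_v\gg1$, and (14) gives $d^2\ll m\log n$. ∎

**Proof of Theorem 3.** Suppose that $n$ is large, $N\ge(\log n)^4$, and $F_{n,k}$ is reducible. Then it has an irreducible factor of degree $d\le m$. Propositions 8 and 12 give
$$\frac m{\log n}\ll d\ll(m\log n)^{1/2}.$$
Hence $m\ll(\log n)^3$. For large $n$, this contradicts $2m+1\ge(\log n)^4$. ∎

## 7. Consequences

**Proof of Theorem 1.** Call $(n,k)$ *regular* if it satisfies the hypotheses of Theorem 3. Enlarging $n_0$, we may assume that $m\ge2$ for every regular pair.

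We first show that $\mathcal N(\alpha)$ contains at most one regular pair. For such a pair, $F_{n,k}$ is a multiple of the minimal polynomial of $\alpha$. So $\alpha$ determines $m$, and it determines the polynomial $f$ with $y=x^\varepsilon f(x^2)$ and $f(0)=1$. By (1),
$$t(1-t)f''+\bigl(\varepsilon+\tfrac12-(k+\varepsilon+\tfrac32)t\bigr)f'+m(\ell+\varepsilon+\tfrac12)f=0.$$
Suppose that two regular pairs give the same $f$. Subtract their equations and evaluate at the $m\ge2$ simple zeros of $f$. The two linear coefficients of $f'$ agree at these zeros, so they are equal. Hence $\varepsilon$ and $k$ agree, and so does $n=2m+\varepsilon+k$.

Next, every $(n,k)\in\mathcal N(\alpha)$ has $N\ge2$, because $\alpha\ne0$. Lemma 5 gives
$$\alpha^2\le\frac{n(n+1)-k^2}{n(n+1)}\le\frac{3N}n.$$
If the pair is not regular, it follows that
$$n<n_0\qquad\text{or}\qquad\alpha^2n<3(\log n)^4.\tag{16}$$
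For $|\alpha|\ge\delta$, this bounds $n$ in terms of $\delta$. So only finitely many non-regular pairs have a root with $|\alpha|\ge\delta$, and these pairs have finitely many roots in total. This proves (b), and the finiteness in (a).

For the bound in (a), note that (16) gives $n\ll\alpha^{-4}$. So the non-regular pairs in $\mathcal N(\alpha)$ have $N\ll(\log(2/|\alpha|))^4$. For fixed $N$ and $\alpha\ne0$, formula (2) shows that $y(\alpha)$ is a polynomial in $\ell$ of degree exactly $m$. Thus at most $m$ values of $k$ occur for each $N$. Summing over $N$ proves (a). ∎

**Proof of Corollary 2.** (a) After a rotation, a circle that is not a great circle has the form $\cos\theta=\alpha$ with $0<|\alpha|<1$. Expand a spherical harmonic of degree $n$ in the basis of §1. The functions $e^{\pm ik\varphi}$ are linearly independent on the circle. So the harmonic vanishes there exactly when every basis function occurring in it has $(n,k)\in\mathcal N(\alpha)$. By Theorem 1, only finitely many degrees occur.

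Conversely, $P_n(\cos\theta)$ vanishes on the equator for every odd $n$.

(b) Expand the harmonic function at the origin into homogeneous harmonic polynomials. Restricting to the rays of the cone shows that each term vanishes on the cone. By the proof of (a), all these terms lie in a fixed space of polynomials of dimension at most $2\,\#\mathcal N(\alpha)$. ∎

**Proof of Corollary 4.** Put $Y=(\log T)^4$. Suppose that $n_0\le n\le T$ and that $F_{n,k}$ is reducible. Then $N<Y$ by Theorem 3.

Let $M=2n+1-2m\le2T$. By Lemma 9(i) with $j=m$, no prime $p>Y$ divides $M$ exactly once. Weight each integer $M\le2T$ with this property by $(2T/M)^{3/4}\ge1$. The number of such integers is then at most
$$(2T)^{3/4}\prod_{p\le Y}(1-p^{-3/4})^{-1}\prod_p\Bigl(1+\sum_{e\ge2}p^{-3e/4}\Bigr).$$
The second product converges. The first is $\exp(O(Y^{1/4}/\log Y))=T^{o(1)}$. Each $M$ arises from at most $Y$ values of $n$, and the result follows. ∎

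**Remark (other dimensions).** On $S^{2q}$, separation of variables produces the Gegenbauer polynomials $C_N^{k+1/2}$ with integers $k\ge q-1$. These are multiples of $P_{N+k}^{(k)}$. Theorem 1 therefore gives the analogue of Corollary 2(a) for geodesic spheres in every even-dimensional round sphere. The analogue is false on $S^3$, where the zonal eigenfunction $\sin((n+1)\theta)/\sin\theta$ vanishes on $\theta=\pi/3$ whenever $3\mid n+1$.
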